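# Every minor-closed graph class has a logarithmic proof labelling scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minor-closed class of graphs has a one-round proof labelling scheme with certificates of $O(\log n)$ bits. This answers a question of Feuilloley, Fraigniaud, Montealegre, Rapaport, Rémila and Todinca, and the bound is optimal. More generally, in graphs excluding a fixed minor, the absence of any fixed coloured topological minor can be certified with $O(\log n)$ bits.

## 1. Introduction

A network is a connected $n$-vertex graph with distinct identifiers from $\{1,\dots,\mathrm{poly}(n)\}$. In a *proof labelling scheme* [18] for a class $\mathcal C$, a prover gives each vertex a certificate. Each vertex then accepts or rejects after reading the identifiers and certificates of itself and its neighbours. Some assignment must make all vertices accept if and only if the network belongs to $\mathcal C$.

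Feuilloley et al. [12, 13] asked whether every minor-closed class has such a scheme with $O(\log n)$-bit certificates. The question is repeated in [5, 6, 10]. Esperet and Lévêque [10] record that even $O(n^\alpha)$ bits, for some $\alpha<1$, appeared difficult. The best previous results are as follows.

- Planar graphs [12] and graphs on a fixed surface [13] have $O(\log n)$-bit schemes. Esperet and Lévêque [10] gave a short proof.
- Bousquet, Feuilloley and Pierron [5] handled $H$-minor-free graphs for several small $H$, and named $K_5$ as the next challenge.
- On graphs of bounded treewidth, Fraigniaud, Montealegre, Rapaport and Todinca [15] certified all $\mathrm{MSO}_2$ properties with $O(\log^2 n)$ bits. Baterisna and Chang [2] obtained $O(\log n)$ for bounded pathwidth, and Cook, Kim and Masařík [6] for bounded treewidth. This settles the classes that exclude a planar graph.
- Esperet and Norin [11] treated all minor-closed classes in an approximate model, where only graphs far from the class must be rejected.

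We answer the question in full.

**Theorem 1.** *Every minor-closed class of graphs has a proof labelling scheme with $O(\log n)$-bit certificates.*

The bound is optimal: $H$-minor-freeness requires $\Omega(\log n)$ bits for every 2-connected $H$ [5]. The theorem covers, for example, $K_t$-minor-free graphs, linklessly and knotlessly embeddable graphs, and graphs with Colin de Verdière invariant at most $k$.

We prove a stronger statement. Let vertices carry input colours from a fixed finite set. A *pattern* is a coloured graph $P$. A *model* of $P$ in $G$ is a subdivision of $P$ in $G$ in which the images of the vertices of $P$, called *branch vertices*, have the prescribed colours.

**Theorem 2.** *For every $t$ and every pattern $P$, the class of $K_t$-minor-free coloured graphs with no model of $P$ has a proof labelling scheme with $O(\log n)$-bit certificates.*

For instance, for fixed $k$ one can certify in such networks that $k$ marked pairs of vertices cannot be joined by disjoint paths.

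**Outline.** The structure theorem for excluded minors is not a characterization, so certifying the structure would not suffice. The verifier must rule out the minor itself.

Section 3 does this for graphs with a suitable layering. The main new ingredient is Lemma 7: optimally chosen partial models leave only boundedly many different traces on any sufficiently deep region. Hence the set of partial solutions below a layer can be described by constant-size labels on the next few layers. The verifier checks that these descriptions form an inductive invariant, and each check involves only a graph of bounded treewidth.

Section 4 constructs the layerings for nearly embedded graphs. Section 5 shows that certification passes through tree decompositions of bounded adhesion. Section 6 combines these results.

## 2. Preliminaries

Graphs are finite and simple unless stated otherwise. We write $N(X)$ for the set of vertices outside $X$ with a neighbour in $X$. A *linkage* is a set of disjoint paths, possibly with single-vertex paths.

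The *order* of a model is its number of branch vertices. We also regard a model $M$ as a subgraph, and write $M[X]$ for its restriction to a vertex set $X$. A linkage is a model whose branch vertices are its ends. A *rerouting of $M$ through* an edge set $Y$ is a model of the same pattern, with the same branch vertices, that uses only edges of $E(M)\cup Y$.

### 2.1 Cited results

**Theorem A** [6]. *For every $w$ and every $\mathrm{MSO}_2$ sentence $\varphi$, the graphs of treewidth at most $w$ that satisfy $\varphi$ have an $O(\log n)$-bit proof labelling scheme.*

**Theorem B** [20]. *For every $h$ there is $w$ with the following property. If a linkage of at most $h$ paths covers $V(G)$, and no other linkage in $G$ joins the same pairs, then $G$ has treewidth at most $w$.*

**Theorem C** [21]. *For every $h$ there is $c$ with the following property. Let $G=\Gamma\cup K$, where $\Gamma$ is a plane graph. Let $v\in V(\Gamma)$ be surrounded by $c$ disjoint nested cycles of $\Gamma$ whose closed discs contain no vertex of $K$. For every linkage in $G$ of at most $h$ paths with all ends in $K$, there is a linkage in $G-v$ joining the same pairs.*

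Let $\Gamma_s$ be the $s\times s$ grid with parallel diagonals added in all squares and one corner joined to all boundary vertices. The next result is proved in [14] for all apex-minor-free classes.

**Theorem D** [14]. *For all $k$ and $s$, every connected graph of Euler genus at most $k$ and sufficiently large treewidth can be contracted to $\Gamma_s$.*

A graph $J$ is *$k$-nearly embedded* if it is the union of a graph $J_0$, drawn in a surface of Euler genus at most $k$, and at most $k$ disjoint graphs called *vortices*, as follows. Each vortex has a closed disc in the surface, and these discs have disjoint interiors. The disc meets $J_0$ exactly in the vertices $w_1,\dots,w_s$ that the vortex shares with $J_0$, and they lie in this order on its boundary. The vortex has a path decomposition $(X_1,\dots,X_s)$ of width at most $k$ with $w_j\in X_j$.

Call a vertex set *admissible* if it is a clique of $J_0$ of size at most three, or is contained in a bag of a vortex.

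**Theorem E** (Robertson and Seymour, in the form of [8, Theorem 4]). *For every $t$ there is $k$ such that every $K_t$-minor-free graph has a rooted tree decomposition $(V_x)$ with sets $A_x\subseteq V_x$ of size at most $k$, satisfying the following. The torso at $x$, minus $A_x$, is $k$-nearly embedded. For every child $y$ of $x$, we have $V_x\cap V_y\subseteq A_y$, and $(V_x\cap V_y)\setminus A_x$ is admissible at $x$.*

### 2.2 Certifiable classes

Until Section 6 we allow certificates on edges as well as vertices. A vertex also reads the certificates of its incident edges. Certificates are *short* if they have $O(\log N)$ bits, where $N\ge2$ bounds the identifiers.

A class $\mathcal G$ of uncoloured graphs is *certifiable* if, for every finite colour set and every pattern $P$, there is a verifier with two properties.

- **Soundness.** It never accepts a connected coloured graph containing a model of $P$, *whether or not that graph belongs to $\mathcal G$*.
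- **Completeness.** It accepts, with short certificates, every colouring of a connected graph of $\mathcal G$ that contains no model of $P$.

A finite union of certifiable classes is certifiable.

We use the standard spanning tree schemes (see [10, 18]). In each component of a subgraph known to its vertices, they certify a common value, the identifier of one of its vertices, and the number of vertices with a locally checkable property. Subtree sizes also certify a preorder numbering, so the range of identifiers in Theorem A is immaterial.

Theorem A extends to graphs with constant-size labels on vertices and edges. Subdivide each edge, and encode the kind and label of each resulting vertex by a number, at least two, of pendant leaves. The new graph has bounded treewidth and can be simulated by the original one. In particular, classes of bounded treewidth are certifiable.

A *rooted* graph has a tuple of distinct vertices called roots. A rooted model maps roots to the corresponding roots. The *$d$-folio* of a rooted coloured graph is the set of rooted patterns, with at most $d$ non-root vertices, that have a rooted model in it (compare [17]). For a bounded number of roots there are finitely many $d$-folios. We need two facts.

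**(F1)** *In a certifiable class, the $d$-folio with a bounded number of roots can be certified, soundly on all connected graphs.*

Encode the roots by colours. Absent patterns are handled by the definition. For each present pattern, certify that each of its branch vertices is marked exactly once. Then mark its paths, and check degrees and disjointness locally.

**(F2)** *Let $K$ be a subgraph of a rooted graph $G$ that meets the rest of $G$ only in a tuple $X$, and contains no root of $G$ outside $X$. Replacing $(K,X)$ by a rooted graph with the same $d$-folio preserves the $d$-folio of $G$.*

Indeed, restrict a model to $K$, add all of $X$ as branch vertices, and replace the resulting rooted model.

**Lemma 3 (apices).** *Let $\mathcal G$ be certifiable and fix $k$. The graphs $G$ having a set $A$ of at most $k$ vertices such that all components of $G-A$ belong to $\mathcal G$ form a certifiable class.*

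*Proof.* Fix $P$. Announce and certify $A$ and the coloured graph $G[A]$. Add to the colour of every other vertex its neighbourhood in $A$.

In a model of $P$, declare its vertices in $A$ and their neighbours in the model to be additional branch vertices. The order is then at most some $d=d(P,k)$. The part of the model in a component of $G-A$ can be transferred to any graph with the same $d$-folio, preserving all edges to $A$ that it needs.

Hence the existence of a model depends only on $G[A]$ and the number of components with each $d$-folio. Certify the folios by (F1), and count one vertex per component along a spanning tree of $G$. ∎

## 3. Layered graphs

A *layering* of a connected graph $G$ is a map $\lambda:V(G)\to\{0,1,\dots\}$ that attains $0$ and changes by at most one along each edge. We call $\lambda(v)$ the *level* of $v$. An edge is *horizontal* if its ends have the same level, and *vertical* otherwise.

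A *region of level $i$* is the vertex set of a component of $G[\lambda\ge i]$. The regions form a rooted tree under inclusion, with root $V(G)$. For a region $D$ of level $i$:

- the *depth in $D$* of a vertex or subregion is its level minus $i$;
- $\mathrm{top}(D)$ is the nonempty set of its vertices of depth $0$;
- the *window* $W_m(D)$ is the subgraph induced by its vertices of depth at most $m$.

Every edge leaving $D$ joins $\mathrm{top}(D)$ to the top of its parent.

The layering is *cohesive* if the top of every non-root region is connected. In that case $W_m(D)$ is connected for $m\ge1$, because an excursion below depth $m$ can be replaced by a path in a top. Thus the windows of the regions of level $i$ are the components of $G[i\le\lambda\le i+m]$.

The layering is *$(h,r)$-flat* if the following holds for every non-root region $D$. Every model of order at most $h$ with no branch vertex in $D$ has a rerouting, through horizontal edges of $W_r(D)$, that meets $D$ only within $W_r(D)$.

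**Theorem 4.** *Let $\omega,\rho:\mathbb N\to\mathbb N$. Suppose every connected graph in $\mathcal G$ has a cohesive layering that is $(h,\rho(h))$-flat for all $h$, and whose windows $W_m(D)$ have treewidth at most $\omega(m)$ for all $m$. Then $\mathcal G$ is certifiable.*

In Sections 3.1–3.3 all layerings are cohesive.

### 3.1 Few paths cross many layers

The next lemma adapts a familiar use of Theorem B; compare [16, 21].

**Lemma 5.** *For every $h$ there is $a=a(h)$ with the following property. Let $D_0\supset\dots\supset D_a$ be regions of consecutive levels, and let $M$ be a model of order at most $h$. Suppose $M[D_0]$ contains $a$ disjoint paths from $\mathrm{top}(D_0)$ to $D_a$. Then some rerouting of $M$ through edges inside the tops of $D_1,\dots,D_a$ omits a vertical edge of $M[D_0]$.*

*Proof.* Take $w$ from Theorem B for $h^2$ paths, and put $b=2w+4$ and $a=b+h$. Choose $b$ of the tops of $D_1,\dots,D_a$, say $C_1,\dots,C_b$, and $b$ of the paths, say $Q_1,\dots,Q_b$, all without branch vertices. Every $Q_i$ meets every $C_j$.

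In $M\cup\bigcup_j G[C_j]$, split each branch vertex into one leaf for each incident edge. This turns $M$ into a linkage $L$ of at most $h^2$ paths. Let $Y$ be the set of vertical edges of $M[D_0]$. A component of $L-Y$ that meets some $C_j$ is contained in it.

Contract every component of $L-Y$. Then contract edges inside each $C_j$ so as to absorb every vertex outside $L$ into a vertex of $L$, never merging two vertices of $L$. Delete loops and redundant parallel edges, and call the result $U$. The image of $L$ covers $V(U)$ and has edge set $Y$. Any other linkage of $U$ joining the same pairs omits an edge of $Y$, and undoing the contractions gives the required rerouting.

If there is no such linkage, then $U$ has treewidth at most $w$. However, the images of the sets $Q_i\cup C_j$ form a bramble. A vertex of $U$ lies in the image of at most one $C_j$. It lies in the images of at most two $Q_i$, since a component of $L-Y$ is a subpath of $L$ containing no whole $Q_i$. So the bramble has order at least $b/2=w+2$, a contradiction. ∎

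Call $M$ *tight in $D$* if no rerouting through horizontal edges of $G[D]$ omits a vertical edge of $M[D]$.

The verifier will check a local form of flatness.

> **LF$(a,r)$.** Let $D$ be a region and $E$ a subregion of depth $a$. Every linkage of fewer than $a$ paths in $W_{a+r+1}(D)$ with ends in $\mathrm{top}(D)$ has a rerouting, through horizontal edges of $W_r(E)$, that meets $E$ only within $W_r(E)$.

This condition follows from $(2a,r)$-flatness.

### 3.2 Sketches

A *$q$-sketch* of a region $D$ is a pair $(F,Q)$ such that:

- $F$ is a subgraph of $W_q(D)$, of any size;
- $Q$ is a rooted pattern with at most $q$ vertices, whose roots are vertices of $\mathrm{top}(D)\setminus V(F)$ and whose other vertices are new.

The sketch is *realizable* if $Q$ has a model in $G[D]-V(F)$ that fixes the roots.

Let $M$ be a model. Its *portals* in $D$ are the vertices of $D$ incident with an edge of $M$ leaving $D$. Let $F$ be the union of the components of $M[D]$ that lie in $W_q(D)$ and contain no branch vertex. The remaining components form a model of a pattern $Q$, whose vertices are their portals and branch vertices, with the portals as roots. If $Q$ has at most $q$ vertices, we say that $M$ *has the $q$-sketch $(F,Q)$ at $D$*. This sketch is realizable.

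**Lemma 6.** *Let $a=a(h)$, suppose LF$(a,r)$ holds, and let*
$$q=q(h,r):=2a+r+2ah+h^2+h.$$
*Every model $M$ of order at most $h$ that is tight in $D$ has a $q$-sketch at $D$.*

*Proof.* We first show that $M$ meets a proper subregion $E$ of $D$ without branch vertices only within $W_{a+r}(E)$.

Suppose not, and let $v$ be a deepest vertex of $M$ in $E$. Let $E'\supset E''$ be the regions in which $v$ has depth $a+r+1$ and $r+1$ respectively. Then $E'\subseteq E$. The components of $M[E']$ are paths in $W_{a+r+1}(E')$ with ends in $\mathrm{top}(E')$. By Lemma 5 and tightness, fewer than $a$ of them meet $E''$. Reroute these using LF$(a,r)$. All new edges lie in $E''$, which the rest of $M$ avoids, so this is a rerouting of $M$. It omits the vertical edges by which $M$ reaches depth $r+1$ in $E''$. This contradicts tightness.

Now consider a component of $M[D]$ that has no branch vertex and does not lie in $W_q(D)$. It is a path between two portals. By the previous paragraph, it meets a region of depth $a$ in $D$ that contains a branch vertex. There are at most $h$ such regions, and by Lemma 5 each meets fewer than $a$ such components. These components therefore have at most $2ah$ portals in total.

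The components with branch vertices contain at most $h$ branch vertices and at most $h^2$ other portals. ∎

We next define how sketches combine. Fix $D$ and $j\ge1$, and choose a sketch $(F_E,Q_E)$ for every region $E$ of depth $j$ in $D$. Their *assembly* is obtained from $G[D]$ by replacing each $G[E]$ with $F_E\cup Q_E$. We keep the edges from outside $E$ to $V(F_E)$ and to the roots of $Q_E$.

A sketch $(F,Q)$ of $D$ *follows from* the chosen sketches if

- $V(F)\cap E\subseteq V(F_E)$ for every $E$, and
- $Q$ has a rooted model in the assembly minus $V(F)$.

We record two observations.

**(S1)** *A sketch that follows from realizable sketches is realizable.* Replace each $Q_E$ by a model in $G[E]-V(F_E)$. These models avoid $F$.

**(S2)** *If $M$ has $q$-sketches at $D$ and at all children of $D$, then the first follows from the others.* For a child $E$, a component of $M[E]$ that meets $F$ lies in $F$, and hence in $F_E$. The required model is $M[D]-V(F)$, with each $M[E]-V(F_E)$ replaced by $Q_E$.

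### 3.3 Boundedly many traces

**Lemma 7.** *For every $q$ and $\rho$ there are $m>q$ and $b$ with the following property. Suppose the layering is $(h,\rho(h))$-flat for all $h$, and let $D$ be a region. Each region $E$ of depth $m$ in $D$ can be given a list $\Lambda(E)$ of at most $b$ realizable $b$-sketches, so that every realizable $q$-sketch of $D$ follows from a choice of one sketch from each list.*

*Proof.* Put $a=a(q)$, $r=\rho(q)$ and $f(\ell)=5(a!+1)\ell$. Define $\ell_0=a$ and $\ell_{i+1}=f(\ell_i)$. Choose $m$ so large that, after any $q$ integers are removed from $[q+1,m-r-3]$, an interval of length $\ell_a$ remains.

**Step 1: optimal models.** Call a vertex of $D$ *deep* if its depth is at least $m$, and an edge *deep* if it has a deep end. Give the deep vertices and edges distinct powers of two as weights, with the vertical edges receiving the largest ones. The *trace* of a model is the set of its deep edges and deep branch vertices. The *weight* of a model is the total weight of its trace, and it determines the trace.

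For every realizable $q$-sketch $(F,Q)$ of $D$, fix a rooted model of $Q$ in $G[D]-V(F)$ of minimum weight and, subject to that, with fewest vertical edges. Call these models *optimal*. Note that changes made at depth greater than $q$ cannot meet $F$.

An optimal model is tight in every region $E$ of depth $m$, because one deep vertical edge outweighs all horizontal edges together. By Lemma 6 it has a $q'$-sketch at $E$, where $q'$ depends only on $q$ and $\rho$. Let $\Lambda(E)$ consist of these sketches, over all optimal models. Each realizable $q$-sketch of $D$ follows from the sketches of its own optimal model. It remains to bound $|\Lambda(E)|$.

Fix $E$. The sketch at $E$ is determined by the part of the trace that lies in $E$ or is incident with $E$. Let $D=D_0\supset\dots\supset D_m=E$ be the chain of regions, and for $v\in D$ put
$$z(v)=\max\{j:v\in D_j\}.$$
An edge along which $z$ changes joins the tops of two consecutive regions of the chain. A *crossing* of $[\alpha,\beta]$ is a path from $z=\alpha$ to $z=\beta$ whose internal vertices satisfy $\alpha<z<\beta$.

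**Step 2: strands.** Let $M$ be optimal. Choose an interval $I\subseteq[q+1,m-r-3]$ of length $\ell_a$ that contains the $z$-value of no branch vertex.

Let $j\in I$, and let $E'\ne D_{j+1}$ be a child of $D_j$. Then $M$ meets $E'$ only within $W_r(E')$. Otherwise flatness would give a rerouting with fewer vertical edges and no new deep edge. So every vertex of $M$ with $z\in I$ has depth at most $m-2$, and is incident with no deep edge.

For $a\le\ell\le\ell_a$, let $c(\ell)$ be the largest number of disjoint crossings in $M$ of a single subinterval of $I$ of length $\ell$. This function is non-increasing. Moreover $c(a)<a$, since otherwise Lemma 5 would again give a rerouting with fewer vertical edges and no new deep edge. Hence some $\ell\in\{\ell_0,\dots,\ell_{a-1}\}$ satisfies
$$c(\ell)=c(f(\ell))=:p<a.$$
Fix an interval $[\alpha,\beta]\subseteq I$ of length $f(\ell)$ and $p$ disjoint crossings of it in $M$. Call them the *strands*, and number them from $1$ to $p$. They have two properties.

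**(i)** *Every vertex of $M$ with $\alpha+\ell<z<\beta-\ell$ lies on a strand.*

Otherwise follow $M$ from that vertex until $z$ first equals $\alpha+1$ or $\beta-1$. This path avoids the strands, whose internal vertices have degree two in $M$. It crosses an interval of length $\ell$ that all strands also cross, contradicting $c(\ell)=p$.

**(ii)** *If $u$ precedes $v$ on a strand, then $z(v)>z(u)-\ell$.*

Otherwise the part up to $u$ and the part from $v$ contain disjoint crossings of $[z(v),z(v)+\ell]$. With the other strands, this again gives $p+1$ crossings.

Delete the internal vertices of the strands. By (i), the rest of $M$ splits into a part $M^-$ with $z\le\alpha+\ell$ and a part $M^+$ with $z\ge\beta-\ell$. The weight of $M$ is the sum of their weights, and the weight of $M^+$ determines the sketch at $E$.

The graph $M^+$ is a model of a pattern with at most $q+p$ vertices, rooted at the last vertices of the numbered strands. The *type* of $M$ consists of $\alpha,\ell,p$ and the isomorphism class of this rooted pattern. The number of types is bounded in terms of $q$ and $\rho$. It therefore suffices to show that, within one type, the weight of $M^+$ takes at most $p!$ values.

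**Step 3: switching between two models.** For a strand $R$, let $R(j)$ be its first vertex with $z=j$. This vertex lies in $\mathrm{top}(D_j)$. Let $R[j,j']$ be the subpath from $R(j)$ to $R(j')$. By (ii), its $z$-values lie in $(j-\ell,j']$.

Let $M,M'$ have the same type, and let $\alpha\le j\le\beta-3\ell$. Let $U$ be the union of

- the paths $R[j,j+2\ell]$, for the strands $R$ of $M$;
- the paths $R'[j+\ell,j+3\ell]$, for the strands $R'$ of $M'$;
- the connected graphs $G[\mathrm{top}(D_x)]$, for $j+\ell<x\le j+2\ell$.

Since $p<\ell$, a set of fewer than $p$ vertices misses one member of each of these three families. Each of the paths meets each of the tops. By Menger's theorem, $U$ contains $p$ disjoint paths from the vertices $R(j)$ to the vertices $R'(j+3\ell)$. Call these paths a *switch at $j$*. A switch induces a permutation of the strand numbers and has no deep edge. Furthermore:

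**(iii)** *The $z$-values of $U$ lie in $(j-\ell,j+3\ell]$. Its vertices with $z\le j$ lie on paths of the first family, and those with $z>j+2\ell$ lie on paths of the second.*

**Step 4: the exchange.** Suppose that $M_0,\dots,M_{p!}$ are optimal models of the same type, and that the weights of the $M_i^+$ strictly decrease. For $1\le i\le p!$, take a switch from $M_{i-1}$ to $M_i$ at $j_i=\alpha+5i\ell$, with permutation $g_i$. Two of the $p!+1$ products $g_i\cdots g_1$, including the empty product, coincide. So there are $s<t$ such that $g_t\cdots g_{s+1}$ is the identity.

Follow the strands of $M_s$ from $\alpha$ to $j_{s+1}$, and take the switch there. Follow the strands of $M_{s+1}$ from $j_{s+1}+3\ell$ to $j_{s+2}$, switch again, and so on. After switch $t$, follow the strands of $M_t$ to $\beta$.

The segments between switches $i$ and $i+1$ have $z$-values in $(j_i+2\ell,j_{i+1}]$. The initial segments have $z\le j_{s+1}$, and the final ones have $z>j_t+2\ell$. By (iii), consecutive portions meet only at their common ends, and non-consecutive portions are disjoint. We obtain $p$ disjoint paths, each joining the start of a strand of $M_s$ to the end of the equally numbered strand of $M_t$.

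Only the initial segments reach $z\le\alpha+\ell$. By the choice of $f$, only the final segments reach $z\ge\beta-\ell$. Since $M_s^+$ and $M_t^+$ model the same rooted pattern, the union of $M_s^-$, the new paths and $M_t^+$ is a rooted model of the same pattern as $M_s$.

This model agrees with $M_s$ at all depths up to $q$, so it realizes the same sketch of $D$. The new paths have no deep edge, so its weight is smaller than that of $M_s$. This contradicts optimality. ∎

### 3.4 Proof of Theorem 4

Fix a pattern $P$ with $h$ vertices. Put $a=a(h)$, $r=\rho(2a)$ and $q=q(h,r)$, and take $m,b$ from Lemma 7.

**Certificates.** The prover supplies $\lambda$. For each region $E$ of level at least $m$, it also supplies the list $\Lambda(E)$ obtained by applying Lemma 7 to the ancestor $m$ levels above $E$.

A sketch $(F,Q)$ of $E$ is encoded by marking $F$, numbering the roots, and writing the isomorphism type of $Q$ on $\mathrm{top}(E)$. Each vertex or edge lies in at most $b+1$ windows $W_b(E)$, distinguished by its depth in them. So all the lists together need only constant-size labels. Ill-formed entries are ignored.

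Call a $q$-sketch of a region $D$ *declared* if it follows from a choice of one sketch from the list of each region of depth $m$ in $D$. The prover certifies four statements.

1. $\lambda$ is a cohesive layering.
2. LF$(a,r)$ holds.
3. For every region $D$, every $q$-sketch that follows from declared sketches of the children of $D$ is declared.
4. The sketch $(\emptyset,P)$ of the root region is not declared.

**Completeness.** With the honest lists, Lemma 7 and (S1) show that the declared sketches are exactly the realizable $q$-sketches. Statement 3 then follows from (S1). Statement 4 holds when $G$ has no model of $P$. Statements 1 and 2 hold by hypothesis.

**Soundness.** Suppose statements 1–3 hold for an arbitrary graph and arbitrary lists, and that $G$ has a model of $P$. Choose one with fewest vertical edges. It is tight in every region, so by Lemma 6 it has a $q$-sketch at every region. By (S2), statement 3 and induction from the leaves, all these sketches are declared. The sketch at the root is $(\emptyset,P)$, so statement 4 fails.

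**Certifying statement 1.** Check that $\lambda$ changes by at most one along edges, and certify that it attains $0$. Name each component of each layer by one of its vertices. For $i\ge2$, certify that each component of layer $i$ has neighbours in at most one component of layer $i-1$, by writing the name of that component throughout it.

Cohesive layerings pass this test. Conversely, suppose the test is passed, and contract the components of the positive layers. Each resulting vertex has at most one neighbour of smaller level and none of equal level. So every connected subgraph has a unique vertex of smallest level, which gives cohesion.

**Certifying statements 2–4.** Let $m'=m+b+a+r+2$. For a given $D$, these statements concern only the window $W=W_{m'}(D)$, labelled with depths and lists. We claim that they are expressed by a fixed $\mathrm{MSO}_2$ sentence about $W$, with statement 4 included only at the root.

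By cohesion, the regions of depth $j$ meet $W$ in the components of its part of depth at least $j$, so they are definable. A family of sketches, one for each region of a given depth, is encoded by a bounded number of vertex and edge sets. Such families can therefore be quantified over. Their assembly is definable in a bounded number of copies of $W$: represent the new vertices and edges of $Q_E$ by copies of one chosen vertex of $\mathrm{top}(E)$. Having a rooted model of a fixed pattern is an $\mathrm{MSO}_2$ property.

By backwards translation [7], "follows from" is $\mathrm{MSO}_2$-definable, and hence so is "declared". Statement 2 quantifies over boundedly many paths, so it is definable as well. This proves the claim.

Run the scheme of Theorem A, with treewidth bound $\omega(m')$, on each component of $G[i\le\lambda\le i+m']$, for every $i$. Each vertex and edge takes part in at most $m'+1$ runs, so the certificates are short. ∎

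## 4. Nearly embedded graphs

We first layer graphs on surfaces, using a tree–cotree decomposition [9] followed by outerplanar peeling [1].

**Lemma 8.** *Let $S$ be a connected graph of Euler genus at most $k$, and let $U$ be a set of at most $k$ vertices. Then $S$ has a cohesive layering $\lambda$ such that:*

1. *$U\cup N(U)$ has level $0$;*
2. *any $m$ consecutive layers induce a graph of treewidth bounded in terms of $k$ and $m$;*
3. *$S[\lambda\ge1]$ has a plane drawing in which, whenever $1\le j<\lambda(v)$, some cycle in layer $j$ surrounds $v$ and encloses no vertex of level less than $j$.*

*Proof.* Assume that $S$ has an edge, and embed it cellularly in a surface of Euler genus $g\le k$. Form a multigraph $S^+$ by adding a vertex in each face, joined to all corners of that face. The new edges form the radial graph $R$, which is also cellularly embedded. Let $T$ be a breadth-first spanning tree of $R$ rooted at a vertex $x$ of $S$.

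There are $g$ edges of $R$ whose union with $T$ has an open disc as its complement. Let $Y$ consist of $x$, these edges, and the paths of $T$ from $x$ to their ends and to $U$. It is obtained from that union by pruning leaves, so its complement is still an open disc. Identify this disc with the plane.

The graph $Y$ meets $S$ only in vertices. Put $L_0=V(Y)\cap V(S)$. For $i\ge1$, let $L_i$ be the set of vertices on the outer face of the plane graph
$$S_i=S-(L_0\cup\dots\cup L_{i-1}).$$
Viewed on the surface, this face contains $Y$ and all deleted vertices and edges. Hence all neighbours in $S_i$ of deleted vertices lie in $L_i$, and the sets $L_i$ form a layering.

Every component of $S_i$ has a deleted neighbour. It therefore meets $L_i$ in its outer boundary, which is connected. This gives cohesion. A vertex of $S_j$ that is not on the outer face is surrounded by a cycle of the outer boundary, and this cycle encloses no deleted vertex. This gives property 3.

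Any $m$ consecutive layers not including $L_0$ induce an $m$-outerplanar graph, of treewidth at most $3m$ [3]. It remains to treat the first $m$ layers.

A vertex of $L_i$, for $i\ge1$, is incident with a face of $S$ contained in the outer face of $S_i$. That face has a deleted vertex on its boundary, since otherwise it would be a whole face of $S_i$. By induction, $L_i$ lies within $R$-distance $2i$ of $Y$. So it suffices to bound the treewidth of the connected subgraph $W$ of $S^+$ induced by the vertices within $R$-distance $2m$ of $Y$.

Put $d(v)=\mathrm{dist}_R(x,v)$. This function changes by at most two along each edge of $S^+$, and takes each value at most $3k+1$ times on $Y$. Suppose $W$ contracts to $\Gamma_s$. Call a *cross* the preimage of the union of a row and a column of the subgrid lying more than $2m$ steps from the boundary.

Crosses are connected and pairwise intersect. By Helly's property for intervals, there is $\delta$ such that every cross has a vertex with $d\in\{\delta,\delta+1\}$. Every cross is therefore within distance $2m$ in $W$ of the set
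$$Y'=\{y\in V(Y):\delta-2m\le d(y)\le\delta+2m+1\},$$
which has at most $(3k+1)(4m+2)$ elements.

Contraction does not increase distances. If $s$ is large, we can choose the row and the column to differ by more than $2m$ from the coordinates of all images of $Y'$. This is a contradiction, so Theorem D bounds the treewidth of $W$.

Finally, merge $L_0$ and $L_1$ and renumber the layers to obtain property 1. ∎

Call a graph *$k$-basic* if it is obtained from a subgraph of a $k$-nearly embedded graph by adding *patches*. These are disjoint, pairwise non-adjacent, connected sets of at most $k$ new vertices, each with an admissible neighbourhood. There may be any number of patches. Induced subgraphs of $k$-basic graphs are $k$-basic.

**Proposition 9.** *For every $k$, the class of $k$-basic graphs is certifiable.*

*Proof.* We verify the hypotheses of Theorem 4 for a connected $k$-basic graph $G$.

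**The layering.** Start with $G\cap J_0$. For each patch whose neighbourhood is a clique of $J_0$ of size at most three, add the edges of that clique. For each vortex, add the path $w_1\dots w_s$ and a new hub adjacent to all the $w_j$. The resulting graph $S$ has Euler genus at most $k$. Apply Lemma 8 to each of its components, with the hubs as $U$.

Give all vortex vertices level $0$. Give each patch the most frequent level among its neighbours, breaking ties arbitrarily, or level $0$ if it has no neighbour. Levels change by at most one along the edges of $G$. Level $0$ is attained in $G$, because a component of $S$ that meets $V(G)$ either lies in $V(G)$ or contains a vortex vertex of $G$.

All vertices of $S$ of positive level belong to $G$. A patch with a neighbour of positive level has at most three neighbours, and they are pairwise adjacent in $S$. If two of them have the same level, the patch has that level too.

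It follows that the non-root regions of $G$ are those of $S$ with patches added. It also follows that every horizontal edge of $S$ of positive level is an edge of $G$ or can be replaced by a horizontal path through a patch. So the layering of $G$ is cohesive.

**Treewidth.** Take a tree decomposition of bounded width of a bounded number of consecutive layers of $S$. If level $0$ is included, add $X_j$ to every bag containing $w_j$, for each vortex. The paths $w_1\dots w_s$ ensure that the result is a tree decomposition. The neighbours of a patch within these layers now lie in one bag, so each patch can be added in a new bag. The width remains bounded.

**Flatness.** Take $c$ from Theorem C for $h^2$ paths, and put $r=c+3$. Let $M$ be a model of order at most $h$ with no branch vertex in a non-root region $D$. Depths below are measured in $D$.

Let $v$ be a vertex of $M$ in $D\cap V(S)$ of depth $r$. We show how to avoid $v$ by rerouting through horizontal edges of depth less than $r$. Repeating this removes all such vertices. After that $M$ cannot reach a greater depth, because consecutive vertices of $S$ along a path of $G$ differ in level by at most one.

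Delete the branch vertices of $M$. This leaves a linkage of at most $h^2$ paths, whose ends lie outside $D$ or in $\mathrm{top}(D)$. Replace each passage through a patch of depth at least two in $D$ by the corresponding edge of $S$. Call the resulting linkage $L$.

Lemma 8 gives $c$ nested cycles around $v$, at depths $3,\dots,r-1$. An edge of $L$ outside the plane graph $S[D\cap V(S)]$ meets that graph only at depths at most two, and hence outside the discs of these cycles. Theorem C, applied to the union of $L$ and the cycles, gives a linkage that joins the same pairs and avoids $v$.

Lift this linkage to $G$. For an edge of $L$, use the original edge or passage. For any other edge, use a horizontal edge or a horizontal path through a patch. Two edges lifted through the same patch share an end, since the patch has at most three neighbours. So different paths lift to disjoint walks. Shorten the walks to paths and restore the branch vertices. This is the required rerouting. ∎

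## 5. Tree decompositions

A *hierarchy* of a connected graph $G$ is a family $\mathcal H$ of nonempty connected vertex sets, including $V(G)$, in which any two members are either nested, or disjoint and non-adjacent. The *children* of a member $B$ are the maximal members properly contained in it. Its *margin* $\mu(B)$ is $B$ minus its children. Every child $B'$ satisfies $N(B')\subseteq\mu(B)\cup N(B)$.

Let $G_B$ be the graph on $B\cup N(B)$ formed by the edges with an end in $B$. A *$c$-piece* of $B$ is obtained from $G_B$ by replacing each child with a nonempty connected set of at most $c$ new vertices having the same neighbourhood. Pieces are connected.

The *adhesion* of $\mathcal H$ is $\max_B|N(B)|$. Its *congestion* is at most $k$ if we can choose a path in $G$ for each $B$ and each pair of vertices of $N(B)$, joining that pair, so that every edge lies on at most $k$ of the paths.

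**Lemma 10.** *Suppose every connected graph in $\mathcal G$ is given a hierarchy of adhesion and congestion at most $k$. Suppose that, for every $c$, the class of all their $c$-pieces is certifiable. Then $\mathcal G$ is certifiable.*

*Proof.* Fix $P$, put $d=|V(P)|$, and assume that $G$ has an edge. Order each set $N(B)$, and call its first vertex the *keeper* of $B$. The keeper of $V(G)$ is an arbitrary vertex.

For each $d$-folio that occurs among the rooted coloured graphs $(G_B,N(B))$ with $B\ne V(G)$, over the whole class, fix one of these graphs as its representative. This gives a finite catalogue of graphs, each with at most $c$ vertices for some $c$. Let $R_B$ be the representative for $B$.

Let $K_B$ be the $c$-piece obtained by substituting $R_{B'}$ for $G_{B'}$, for each child $B'$. Call the inserted vertices the *gadget* of $B'$. Suppose $G$ has no model of $P$. By (F2), neither has $K_{V(G)}$, and every other $(K_B,N(B))$ has the $d$-folio of $R_B$.

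**Simulation.** The network simulates the disjoint union of the graphs $K_B$. A copy of a vertex $v$ is hosted by $v$, and the gadget of $B$ is hosted by the keeper of $B$. Each virtual vertex has a short identifier that includes the identifier of its host.

For each virtual edge, the prover forms a record containing its certificate and the identifiers, colours and certificates of both ends. If the two hosts differ, the record is written along a directed path between them. Every vertex that sees the record checks that its net outflow is $1$ at the first host, $-1$ at the second, and $0$ elsewhere. Thus if one host sees the record, the other exists and sees it too. If the hosts coincide, the record is written on an edge at that host.

Hosts check that their records describe each virtual vertex consistently, with no loops or parallel edges. Any accepted assignment then defines a virtual graph on which the hosts can run a verifier.

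The honest prover writes boundedly many records on each edge:

- A virtual edge between two copies uses the corresponding edge of $G$, which occurs in exactly one piece.
- If $|N(B)|\ge2$, the edges incident with the gadget of $B$ use the paths chosen for $B$. When both ends are hosted by the keeper, use the first edge of one of these paths from the keeper.
- If $|N(B)|=1$, they use an edge from the keeper into $B$. Here $B$ is a component of $G$ minus its keeper, so each edge serves at most two such sets.

**Checks.** Number the members of the hierarchy so that children have larger numbers than their parents. The *name* of $B$ is its number together with the identifier of its keeper. Every vertex of $K_B$ carries a header containing this name, the name of the parent, the list $N(B)$, and $R_B$. The following are certified.

1. Each virtual component has a constant header, and contains a copy of its keeper and of each listed vertex. No vertex has two copies under the same name. Hence different components have different names.
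2. Only one name, announced throughout $G$, has no parent, and its list is empty. Every other name has a parent with a smaller number.
3. The keeper of each component with a parent hosts a gadget for it. The gadget lies in the parent component and is attached to the copies of the listed vertices as in $R_B$. Every virtual vertex is a copy or lies in exactly one such gadget.
4. All copies of a vertex $v$ have its colour, and exactly one of them is not listed in its own header. Listed copies are pairwise non-adjacent. The virtual edges between copies correspond bijectively to the edges of $G$.
5. The parentless component has no model of $P$. Every other component, rooted at its listed copies, has the $d$-folio of $R_B$.

Items 1–4 need only local checks and spanning trees. Item 5 uses the hypothesis and (F1).

Suppose all checks pass. The components form a rooted tree. Working from the leaves, substitute each component for its gadget. Every copy of a vertex $v$ is eventually identified with its unique unlisted copy, so by item 4 the result is $G$. By item 5 and (F2), it has no model of $P$. ∎

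We now remove the assumption on congestion. The idea of splitting the load between two paths comes from Bojańczyk and Pilipczuk [4].

**Theorem 11.** *Suppose every connected graph in $\mathcal G$ is given a hierarchy of adhesion at most $k$. Suppose that, for every $c$, the class of all induced subgraphs of their $c$-pieces is certifiable. Then $\mathcal G$ is certifiable.*

*Proof.* Let $\mathcal H$ be the hierarchy of $G$. For $B\in\mathcal H$, let $I_B$ be obtained from $G_B$ by contracting each child to a vertex. Call a child *critical* if its vertex separates two vertices of $N(B)$ in $I_B$. Let $\mathcal H'$ be the hierarchy obtained by removing all critical members. We verify the hypotheses of Lemma 10 for $\mathcal H'$.

**Congestion.** For each pair $u,v\in N(B)$, choose two $u$–$v$ paths in $I_B$, possibly equal, that share no non-critical child. They exist by the max-flow min-cut theorem, with capacity one on non-critical children and unlimited capacity elsewhere.

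Process $\mathcal H$ from the root downwards. Each member $B$ holds a multiset of *requests*, which are pairs in $N(B)$ to be joined in $G_B$. It inherits some from its parent. If $B\in\mathcal H'$, it adds one request for each pair in $N(B)$. It then divides the requests for each pair as evenly as possible between the two chosen paths. Whenever a request passes through a child, that child inherits a request for the two adjacent vertices of the path.

By induction, every member holds at most $3k^2$ requests. A critical child inherits at most $3k^2$ and adds none. A non-critical child inherits at most $(3k^2+k^2)/2$ and adds at most $k^2$.

Each edge of $G$ is used directly only by the smallest member that meets it. Expanding the requests into walks and shortening these to paths shows that $\mathcal H'$ has congestion at most $3k^2$.

**The pieces.** Let $K$ be a $c$-piece of a member $C$ of $\mathcal H'$. If $C=V(G)$, then $C$ has no critical children and $K$ is a $c$-piece of $\mathcal H$.

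Otherwise, let $\mathcal B$ consist of $C$ and all members reached from it by repeatedly passing to critical children. The vertices of $K$ are those of $N(C)$, those of the margins $\mu(B)$ in $\mathcal H$ for $B\in\mathcal B$, and those replacing the non-critical children of these members. Put
$$Z=\bigcup_{B\in\mathcal B}N(B),\qquad w=2k^2+k.$$
Every component $Q$ of $K-Z$ lies within the margin and replacement sets of a single $B\in\mathcal B$. So $Q$ is an induced subgraph of a $c$-piece of $\mathcal H$.

*Claim. The graph $K[Z]$ has a tree decomposition with bags of size at most $w$ in which each $N_K(Q)$ lies in a bag.*

Fix $B\in\mathcal B$. Let $Z_B$ be the union of $N(B)$ and the neighbourhoods of the critical children of $B$. Then $Z_B=Z\cap(\mu(B)\cup N(B))$.

Call the components of $I_B$ minus its critical children *cells*. Contracting the cells gives a connected bipartite graph between cells and critical children. In this graph, measure distances from the cell of a fixed vertex $u\in N(B)$.

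Each critical child separates $u$ from some $v\in N(B)$. It therefore lies on a fixed shortest path to the cell of $v$. Hence at most $k$ critical children have any given distance. Define
$$X_{B,j}=N(B)\cup\bigcup\{N(B'):B'\text{ is a critical child at distance }2j-1\text{ or }2j+1\}.$$
These sets have size at most $w$. A vertex of $Z_B$ in a cell at distance $2j$ belongs to $X_{B,j}$. Unless it lies in $N(B)$, the only other such sets that can contain it are $X_{B,j\pm1}$. So the sets $X_{B,j}$ form a path decomposition on $Z_B$ in which the vertices of $Z_B$ in any one cell share a bag.

Each edge of $K[Z]$, and each set $N_K(Q)$, lies in one cell of some $B$, and hence in a bag. For each critical child $B'$ of $B$, attach the path decomposition of $B'$ to a bag of $B$ containing $N(B')$. Since every bag of $B'$ contains $N(B')$, and the margins are disjoint, the result is a tree decomposition. This proves the claim.

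Now give $K$ the hierarchy consisting of $V(K)$ and the components of $K-Z$. Its adhesion is at most $w$. Routing the pairs of $N_K(Q)$ through $Q$ shows that its congestion is at most $w^2$.

The piece of a component $Q$ is $Q$ with at most $w$ extra vertices. These pieces form a certifiable class by the hypothesis and Lemma 3. By the claim, the $c'$-pieces of $V(K)$ have treewidth at most $w+c'$, so they also form a certifiable class.

Lemma 10 now shows that, for each $c$, the graphs $K$ form a certifiable class. A second application of Lemma 10, to $\mathcal H'$, completes the proof. ∎

## 6. Proofs of Theorems 1 and 2

We first show that the class of $K_t$-minor-free graphs is certifiable. Take the decomposition of a connected such graph $G$ given by Theorem E. For each node $x$, let $U_x$ be the set of vertices that occur only in bags at or below $x$. The components of the graphs $G[U_x]$ form a hierarchy of adhesion at most $k$.

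For a member $B$, let $x$ be the lowest node such that $B$ is a component of $G[U_x]$. The children of $B$ are the components of the graphs $G[U_y]$ that lie in $B$, where $y$ ranges over the children of $x$. Thus $\mu(B)\cup N(B)\subseteq V_x$, and the neighbourhood of each child of $B$ lies in some $V_x\cap V_y$.

Deleting $A_x$ from a $c$-piece of $B$ therefore leaves a $\max(k,c)$-basic graph. The same holds for every induced subgraph of the piece. By Proposition 9 and Lemma 3, these graphs form a certifiable class for each $c$. By Theorem 11, the $K_t$-minor-free graphs are certifiable.

For every graph $H$, containing $H$ as a minor is equivalent to containing a model of one of finitely many patterns. Indeed, each branch set of the minor can be reduced to a tree with at most $|V(H)|$ leaves.

For Theorem 2, run the verifiers for $P$ and for the patterns associated with $K_t$.

For Theorem 1, the class of all graphs is trivial. Any other minor-closed class excludes some $K_t$, and is defined by finitely many excluded minors [19]. Run the verifiers for all the associated patterns.

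In both cases, graphs in the class are accepted with $O(\log n)$ bits on each vertex and edge. All other connected graphs are rejected, because the verifiers are sound on arbitrary connected graphs.

It remains to remove the edge certificates, as in [10, 12]. The graphs in the class have bounded degeneracy, so they have orientations of bounded outdegree. Store the certificate of each edge at its tail, together with the identifier of its head. Both ends can read it and check that exactly one certificate was supplied for the edge. Every vertex then holds $O(\log n)$ bits. ∎

## References

1. B. S. Baker. Approximation algorithms for NP-complete problems on planar graphs. *J. ACM* 41 (1994).
2. D. A. Baterisna, Y.-J. Chang. Optimal local certification on graphs of bounded pathwidth. arXiv:2502.00676.
3. H. L. Bodlaender. A partial $k$-arboretum of graphs with bounded treewidth. *Theoret. Comput. Sci.* 209 (1998).
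4. M. Bojańczyk, Mi. Pilipczuk. Definability equals recognizability for graphs of bounded treewidth. LICS 2016.
5. N. Bousquet, L. Feuilloley, T. Pierron. Local certification of graph decompositions and applications to minor-free classes. arXiv:2108.00059.
6. L. Cook, E. J. Kim, T. Masařík. A tight meta-theorem for LOCAL certification of MSO₂ properties within bounded treewidth graphs. PODC 2025; arXiv:2503.19671.
7. B. Courcelle, J. Engelfriet. *Graph Structure and Monadic Second-Order Logic.* Cambridge University Press, 2012.
8. R. Diestel, K. Kawarabayashi, T. Müller, P. Wollan. On the excluded minor structure theorem for graphs of large treewidth. *J. Combin. Theory Ser. B* 102 (2012); arXiv:0910.0946.
9. D. Eppstein. Dynamic generators of topologically embedded graphs. SODA 2003.
10. L. Esperet, B. Lévêque. Local certification of graphs on surfaces. arXiv:2102.04133.
11. L. Esperet, S. Norin. Testability and local certification of monotone properties in minor-closed classes. ICALP 2022.
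12. L. Feuilloley, P. Fraigniaud, P. Montealegre, I. Rapaport, É. Rémila, I. Todinca. Compact distributed certification of planar graphs. PODC 2020.
13. L. Feuilloley, P. Fraigniaud, P. Montealegre, I. Rapaport, É. Rémila, I. Todinca. Local certification of graphs with bounded genus. arXiv:2007.08084.
14. F. V. Fomin, P. A. Golovach, D. M. Thilikos. Contraction obstructions for treewidth. *J. Combin. Theory Ser. B* 101 (2011).
15. P. Fraigniaud, P. Montealegre, I. Rapaport, I. Todinca. A meta-theorem for distributed certification. *Algorithmica* 86 (2024).
16. P. A. Golovach, G. Stamoulis, D. M. Thilikos. Combing a linkage in an annulus. *SIAM J. Discrete Math.* 37 (2023).
17. M. Grohe, K. Kawarabayashi, D. Marx, P. Wollan. Finding topological subgraphs is fixed-parameter tractable. STOC 2011.
18. A. Korman, S. Kutten, D. Peleg. Proof labeling schemes. *Distrib. Comput.* 22 (2010).
19. N. Robertson, P. D. Seymour. Graph minors XX. Wagner's conjecture. *J. Combin. Theory Ser. B* 92 (2004).
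20. N. Robertson, P. D. Seymour. Graph minors XXI. Graphs with unique linkages. *J. Combin. Theory Ser. B* 99 (2009).
21. N. Robertson, P. D. Seymour. Graph minors XXII. Irrelevant vertices in linkage problems. *J. Combin. Theory Ser. B* 102 (2012).
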